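\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\renewcommand{\P}{\mathrm P}
\newcommand{\E}{\mathrm E}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\dis}{\Leftrightarrow}
\newcommand{\cG}{\mathcal G}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1 (#2).}}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Crossover exponents for the 3d random field Ising model]{Disorder relevance and exact crossover exponents for the three-dimensional random field Ising model}
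\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Ising model on $\Z^3$ at its critical temperature, in a Gaussian random field of small strength $\eps$. We prove that the susceptibility is of order $\eps^{-2}$. This is the exact exponent predicted by the crossover theory of Fishman and Aharony. Correlations decay exponentially, and the correlation length is, up to constants, the scale at which the Caravenna--Sun--Zygouras framework places the weak disorder continuum limit. We also determine the order of the magnetization in a small uniform field, of the Edwards--Anderson parameter and of the singular part of the free energy. We do not assume that the critical exponents of the pure model exist. The proof uses recent hyperscaling estimates for the pure model.
\end{abstract}

\keywords{Random Field Ising Model, Disorder Relevance, Crossover Exponent, Correlation Length, Disagreement Percolation}
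\subjclass[2020]{Primary: 82B44; Secondary: 82B27, 60K35}
\maketitle
\tableofcontents

\section{Introduction}

Disorder is called \emph{relevant} when it changes the critical behavior of a system, however weak it is. One then wants to know at which length the change takes place, and what the system looks like beyond that length. We answer both questions, up to multiplicative constants, for the critical Ising model on $\Z^3$ in a Gaussian random field.

This section is informal. The results are stated in Section~\ref{sec:results} and the tools are collected in Section~\ref{sec:tools}. The proofs occupy Sections~\ref{sec:main} to~\ref{sec:screen}, with one geometric lemma left to the Appendix. We write $|x|$ for the maximum norm, $\La_r(x):=\{y\in\Z^3:|y-x|\le r\}$ and $\La_r:=\La_r(0)$, rounding radii when necessary. The symbols $\lesssim$ and $\asymp$ hide constants that do not depend on the scales or on the fields.

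\subsection{From the continuum scale to the correlation length}

Caravenna, Sun and Zygouras \cite{CSZ17} proposed to understand disorder relevance through continuum limits. Suppose that the spin of a critical model in dimension $d$ has scaling dimension $\Delta<d/2$, and that its rescaled correlations converge in $L^2$. In a box of side $r$, a random field of strength $\eps\asymp r^{-(d/2-\Delta)}$ then gives a partition function with a random limit. They carried this out for the planar Ising model.

The relevant scale can be defined without exponents. Let $g(r)$ be the critical two-point function on $\Z^3$ at distance $r$ along an axis, and put
\begin{equation}\label{eq:L}
\chi_r:=r^3g(r),\qquad L=L(\eps):=\min\{r\in\mathbb N:\ \eps^2\chi_r\ge1\}.
\end{equation}
An expansion in the disorder describes boxes of side $O(L)$. It does not say whether $L$ is the true correlation length, or even whether the susceptibility is finite.

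Physics gives a precise prediction \cite{FA79}. The susceptibility at reduced temperature $t$ should have the form $t^{-\gamma}\mathcal F(\eps^2t^{-\varphi})$, and the crossover exponent $\varphi$ should equal the susceptibility exponent $\gamma$ of the pure model. At $t=0$ this reads $\chi\asymp\eps^{-2\gamma/\varphi}=\eps^{-2}$. The unknown exponents of the three-dimensional model cancel.

\subsection{General strategy and results}

We prove that, at the critical temperature of the pure model on $\Z^3$,
\[
\text{susceptibility}\asymp\eps^{-2},\qquad \text{correlation length}\asymp L,\qquad \tfrac12\eps^2-\text{free energy}\asymp L^{-3}.
\]
The main point is exponential decay on the scale $L$. The Imry--Ma mechanism cannot give this by itself, since in three dimensions order survives weak disorder at every lower temperature.

Take two copies of the system in a box of side $nL$, with plus and minus boundary conditions, and consider their cluster of disagreements attached to the boundary. We divide the box into blocks of side comparable to $L$ and count as follows.
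\begin{enumerate}
\item The pure critical model has bounded surface tension across annuli. By an Aizenman--Wehr argument, the volume of the cluster is then at most that carried by $O(n^{3/2})$ typical blocks.
\item The cluster cannot visit many more blocks by being thin in them. This is the hardest step. It rests on the fact that a uniform field of the order of the inverse block magnetization, times a large constant, screens all boundary influence.
\item A crossing is tortuous, and needs $n^{1+\alpha}$ blocks. Hence, at some stage of its exploration, the cluster has only about $n^{1/2-\alpha}$ active blocks.
\item By the infrared bound, each active block has probability $O(n^{-1/2})$ to complete the crossing.
\end{enumerate}
The powers $3/2$, $1$ and $1/2$ cancel exactly, and tortuosity decides in favor of decay.

\subsection{Discussion and perspectives}\

\medskip\noindent\textbf{1. (Earlier work).}
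In the plane, a random field destroys order at all temperatures \cite{AW90} and correlations decay exponentially \cite{DX21,AHP20}. At the critical temperature the continuum model was constructed in \cite{CSZ17,BS22}, and the correlation length is of order $\eps^{-8/7}$ \cite{DHX23}. On $\Z^3$, order persists under weak disorder at low temperature \cite{BK88}, and in fact at every temperature below the critical one \cite{DLX24}. Above it, correlations decay exponentially in any field, by the inequality of Ding, Song and Sun \cite{DSS23}. At the critical temperature that inequality only bounds correlations by those of the pure model, which are not summable. We know of no published determination of a critical exponent of the disordered model on $\Z^3$.

\medskip\noindent\textbf{2. (What is borrowed).}
Our theorems depend on four estimates for the pure model that appear in very recent preprints. They are due to Huang, to Chang, Liu, Ma and Xu, and to Li, Mei and Xia \cite{LMX26}, and are stated in Theorem~\ref{th:known}. The combination of disagreement percolation, surface tension and Aizenman--Burchard tortuosity \cite{AB99} comes from the planar works \cite{DX21,AHP20}. Lemma~\ref{lem:cap} is a linear version of an idea from \cite{LMX26}: compensate the magnetization on a surface, then cut edges with the means held fixed. Propositions~\ref{prop:ann} and~\ref{prop:screen} concern the pure model and serve here as tools. Related estimates for Bernoulli percolation are in \cite{GLZ26}.

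\medskip\noindent\textbf{3. (Continuum limits).}
For the planar model, \cite{CSZ17} conjectures that the free energy at weak disorder is governed by the continuum scale, and that disorder smooths the critical isotherm. Theorem~\ref{th:exp} proves the three-dimensional counterpart of both statements, up to constants. We do not construct a continuum limit, nor prove that the amplitudes converge.

\medskip\noindent\textbf{4. (Open problems).}
We work at the pure critical temperature and with Gaussian fields. The same crossover theory predicts that the critical temperature is shifted by order $\eps^{2/\gamma}$. We do not prove this, and we say nothing about the exponents at the shifted critical point.

\section{Main results}\label{sec:results}

Fix $\beta:=\beta_c(\Z^3)$. For finite $\La\subset\Z^3$ and $f\in\R^\La$, let $\av{\cdot}^\pm_{\La,f}$ be the Ising measure with plus or minus boundary condition and weight
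\[
\exp\Big\{\beta\sum_{x\sim y}\sigma_x\sigma_y+\sum_{x\in\La}f_x\sigma_x\Big\}.
\]
Let $\mu$ be the Gibbs state for $f=0$, which is unique \cite{ADS15}. Put $G(x,y):=\mu(\sigma_x\sigma_y)$ and $g(r):=G(0,re_1)$, and define $\chi_r$ and $L$ by \eqref{eq:L}.

Let $(\omega_x)_{x\in\Z^3}$ be independent standard Gaussians, with law $\bbP$ and expectation $\bbE$. The \emph{random field Ising model} has $f_x=\eps\omega_x+h$. We allow $|h|\le\eps L^{-3/2}$, which is the typical size of the average of the random field over $\La_L$.

\begin{theorem}[Exponential decay]\label{th:decay}
There are $\eps_0,c,C>0$ such that, for $0<\eps\le\eps_0$, $|h|\le\eps L^{-3/2}$ and all $r\ge1$,
\begin{equation}\label{eq:decay1}
\bbE\big[\av{\sigma_0}^+_{\La_r,f}-\av{\sigma_0}^-_{\La_r,f}\big]\le C\sqrt{g(r)}\,e^{-cr/L}.
\end{equation}
In particular there is a.s.\ a unique Gibbs state $\av{\cdot}_{\eps,h}$. Its covariances satisfy
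\begin{equation}\label{eq:decay2}
0\le\bbE\av{\sigma_0;\sigma_x}_{\eps,h}\le C\,G(0,x)\,e^{-c|x|/L},\qquad x\in\Z^3 .
\end{equation}
\end{theorem}

Define the susceptibility, the correlation length and the quenched free energy by
\begin{gather*}
\chi(\eps,h):=\sum_x\bbE\av{\sigma_0;\sigma_x}_{\eps,h},\qquad
\xi(\eps,h)^2:=\frac1{\chi(\eps,h)}\sum_x|x|^2\,\bbE\av{\sigma_0;\sigma_x}_{\eps,h},\\
F(\eps):=\lim_{r\to\infty}\frac1{|\La_r|}\,\bbE\log\big\langle e^{\eps\sum_{x\in\La_r}\omega_x\sigma_x}\big\rangle^+_{\La_r,0}.
\end{gather*}

\begin{theorem}[Crossover exponents]\label{th:exp}
Uniformly over $0<\eps\le\eps_0$ and $0\le h\le\eps L^{-3/2}$,
\begin{gather}
\chi(\eps,h)\asymp\eps^{-2},\qquad \xi(\eps,h)\asymp L,\qquad \bbE\av{\sigma_0}_{\eps,h}\asymp h\,\eps^{-2},\label{eq:exp1}\\
\bbE\big[\av{\sigma_0}_{\eps,0}^2\big]\asymp g(L),\qquad \tfrac12\eps^2-F(\eps)\asymp L^{-3}.\label{eq:exp2}
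\end{gather}
\end{theorem}

\begin{remark}\rm
By \eqref{eq:reg} below, $\eps^{-1}\lesssim L\lesssim\eps^{-4/3}$. If $g(r)=r^{-1-\eta+o(1)}$, then $\xi=\eps^{-2/(2-\eta)+o(1)}$.
\end{remark}

\section{Tools}\label{sec:tools}

\subsection{Known results on the pure model}

We write
\[
\pi(r):=\sqrt{g(r)},\qquad V_r:=r^3\pi(r),
\]
so that $\chi_r=V_r\pi(r)$. The letter $\phi$ denotes an FK-Ising measure with $p=1-e^{-2\beta}$. We use freely the FKG, Griffiths and GHS inequalities, the Edwards--Sokal coupling and comparison between boundary conditions.

\begin{theorem}[see \cite{LMX26}]\label{th:known}
The following hold, uniformly in $r\ge1$.
\begin{enumerate}
\item[(a)] $\sum_{x\in\La_r}G(0,x)^2\lesssim r^3g(r)^2$.
\item[(b)] $\av{\sigma_0}^+_{\La_r,0}\lesssim\pi(r)$.
\item[(c)] $\av{\ind_E}^+_{\La_{4r},0}\lesssim\mu(E)$ for every event $E$ depending on the spins in $\La_r$.
\item[(d)] For the free FK-Ising measure on any finite graph,
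\[
\phi(b\lr y,\ b\lr z)\le2\sqrt{\phi(b\lr y)\,\phi(b\lr z)\,\phi(y\lr z)}.
\]
\end{enumerate}
\end{theorem}

Part (a) is the bound (UB) of \cite{LMX26}, proved by Huang and by Chang, Liu, Ma and Xu; the references are given before Proposition~1.3 there. Parts (b), (c) and (d) are Proposition~1.3, Proposition~3.1 with $s=L$, and Theorem~1.4 of \cite{LMX26}.

The Messager--Miracle-Sol\'e inequalities \cite{MMS77} say that $G(0,x)$ is non-increasing in each $|x_i|$, and that $g(3|x|)\le G(0,x)\le g(|x|)$. We claim that
\begin{equation}\label{eq:reg}
G(0,x)\asymp g(|x|),\qquad (r/R)^{3/2}\lesssim g(R)/g(r)\lesssim r/R\qquad(1\le r\le R).
\end{equation}
Indeed, (a) gives $r^3g(3r)^2\lesssim R^3g(R)^2$. This yields the lower bound and the first relation, and hence
\begin{equation}\label{eq:sums}
\sum_{x\in\La_r}G(0,x)\asymp\chi_r,\qquad
\sum_{k\le r}k\,g(k)\lesssim r^2g(r),\qquad \sum_{k\le r}\pi(k)\lesssim r\pi(r).
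\end{equation}
The upper bound in \eqref{eq:reg} is then the sliding-scale infrared bound $\chi_R/R^2\lesssim\chi_r/r^2$ of \cite[Theorem~5.6]{ADC21}. Note that $\eps^2\chi_L\asymp1$ and $\eps L^{-3/2}\asymp1/V_L$.

The \emph{Ding--Song--Sun (DSS) inequality} \cite{DSS23} states that in any finite ferromagnet, for any field $f$ and any field $k\ge0$,
\[
\av{\sigma_x}_{f+k}-\av{\sigma_x}_{f-k}\le\av{\sigma_x}_{k}-\av{\sigma_x}_{-k},\qquad 0\le\av{\sigma_x;\sigma_y}_f\le\av{\sigma_x\sigma_y}_0 .
\]
Infinite fields are allowed, by taking limits. Thus on a subgraph of $\Z^3$, in any field, covariances are bounded by $G$, and changing the boundary condition outside $\La_r(x)$ changes $\av{\sigma_x}$ by $O(\pi(r))$.

\subsection{Effective couplings and disagreement percolation}

Consider a subgraph of $\Z^3$ with a field $f$, and disjoint sets $A,B$. Let $Z^{st}$ be the partition function with $A$ pinned to $s$ and $B$ pinned to $t$. The \emph{effective coupling}, a multiple of the surface tension of \cite{AHP20}, is
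\[
J(A,B;f):=\frac14\log\frac{Z^{++}Z^{--}}{Z^{+-}Z^{-+}}.
\]
It does not depend on the values of $f$ on $A\cup B$.

\begin{lemma}\label{lem:J}
\begin{enumerate}
\item[(i)] $J(A,B;f)$ increases with $A$ and with $B$, and $0\le J(A,B;f)\le J(A,B;0)$. At zero field $J$ increases with the graph, and $\tanh J(A,B;0)$ is subadditive in $A$.
\item[(ii)] For configurations $\alpha,\alpha'$ on $A$ and $\tau,\tau'$ on $B$,
\[
\P(\alpha|\tau)\P(\alpha'|\tau')\le e^{8J(A,B;f)}\,\P(\alpha|\tau')\P(\alpha'|\tau).
\]
\item[(iii)] If $A\subset\La_r$ and $B\subset\La_{r+1}^c$, then $J(A,B;f)\le2J(A,\La_r^c;f)\,J(\La_{r+1},B;f)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By FKG, for $\tau\ge\tau'$ the function $\alpha\mapsto\log[\P(\alpha|\tau)/\P(\alpha|\tau')]$ is increasing. Its oscillation is at most $4J$, with equality for $\tau\equiv+$ and $\tau'\equiv-$. Comparing general $\tau,\tau'$ with $\tau\wedge\tau'$ gives (ii). Summing over some of the spins can only decrease the oscillation, which gives monotonicity in $A$, and by symmetry in $B$.

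Contract $A$ and $B$ to vertices $a$ and $b$. For suitable fields at $a$ and $b$, the pair $(\sigma_a,\sigma_b)$ is symmetric with covariance $\tanh J(A,B;f)$. By DSS this is at most $\av{\sigma_a\sigma_b}_0=\tanh J(A,B;0)$. The rest of (i) follows from Griffiths' inequality, and from the subadditivity of $\av{\sigma_b}$ in non-negative fields, a consequence of GHS.

For (iii), decompose the partition functions according to the spins on $\{|x|=r+1\}$. By (ii), the kernel from these spins to those on $A$ has projective diameter at most $8J(A,\La_r^c;f)$. By Birkhoff's theorem \cite{B57}, a positive kernel of diameter $\Delta$ contracts oscillations of log-ratios by the factor $\tanh(\Delta/4)$.
\end{proof}

We use the two-replica representation of \cite{CMR98}. Let $\sigma,\sigma'$ be independent configurations, and mark each edge independently with probability $1-e^{-4\beta}$. A marked edge is \emph{blue} if $(\sigma,\sigma')=(+,-)$ at both its endpoints. We write $A\dis B$ if a blue path joins $A$ to $B$.

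\begin{lemma}\label{lem:blue}
\begin{enumerate}
\item[(i)] Let $\sigma\sim\av{\cdot}^+_{\La,f}$ and $\sigma'\sim\av{\cdot}^-_{\La,f}$, and put $D:=\{x:x\dis\La^c\}$. Reversing $\sigma$ on $D$ gives a configuration with law $\av{\cdot}^-_{\La,f}$.
\item[(ii)] If the two copies have the same field $f$ outside $A\cup B$, then, given any values of both copies on $A\cup B$,
\[
\P(A\dis B)\le1-e^{-4J(A,B;f)}\le4\tanh J(A,B;f).
\]
\item[(iii)] If the two copies have the same law, then $\av{\sigma_x;\sigma_y}=4\P(x\dis y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given $\sigma+\sigma'$, the variable $\tau=(\sigma-\sigma')/2$ is a zero-field Ising model at inverse temperature $2\beta$ on $\{\tau\ne0\}$. The marked edges along which $\tau$ is constant and non-zero form its FK representation. So exchanging $\sigma$ and $\sigma'$ on clusters that meet no pinned site preserves the law. This gives (i), and also (iii), since $\av{\sigma_x;\sigma_y}=2\E[\tau_x\tau_y]$.

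The event in (ii) is increasing in $(\sigma,-\sigma')$. It is therefore most likely when $(\sigma,\sigma')=(+,-)$ on $A\cup B$. In that case, exchanging the copies on the clusters of $A$ shows that its complement has probability $Z^{-+}Z^{+-}/(Z^{++}Z^{--})$.
\end{proof}

We shall also use the following \emph{Peierls bound}. Let $(E_z)_{z\in s\Z^3}$ be events such that $\P(\bigcap_{z\in I}E_z)\le\kappa^{|I|}$ whenever the points of $I$ are at mutual distance at least $20s$. Suppose that $\kappa$ is below an absolute constant $\kappa_0$. Then, with probability at least $1-2^{-m}$, every self-avoiding path of $m$ sites in $s\Z^3$ from a given site has at least $m/2$ sites at which $E_z$ fails. This follows by counting paths and their subsets.

\subsection{Two estimates for the pure model}

Put $J(r,R):=J(\La_r,\La_R^c;0)$, computed in $\Z^3$. The next two results are proved in Sections~\ref{sec:ann} and~\ref{sec:screen}.

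\begin{proposition}[Annulus estimate]\label{prop:ann}
For every $\delta>0$ there is $C_\delta$ such that $J(r,R)\le C_\delta(r/R)^{1/2}$ whenever $r\ge1$ and $R\ge(1+\delta)r$.
\end{proposition}

By Lemma~\ref{lem:J}(i)--(ii), this has a consequence that we call \emph{mixing}. In any field, the laws of the spins in $\La_r$ under any two boundary conditions outside $\La_R$ have a density ratio of at most $\exp\{8C_\delta(r/R)^{1/2}\}$. The same comparison applies to the free measure on $\La_{R+1}$, and to infinite-volume states, since they are mixtures of such laws.

\begin{proposition}[Screening]\label{prop:screen}
Let $W:=\La_{3\ell}\setminus\La_{2\ell}$ and $J_\ell(f):=J(\La_\ell,\La_{4\ell}^c;f)$. Then
\[
\lim_{K\to\infty}\ \limsup_{\ell\to\infty}\ J_\ell\big(KV_\ell^{-1}\ind_W\big)=0 .
\]
\end{proposition}

\section{Proof of the main results}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{th:decay}]
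Let $f=\eps\omega+h$. For a box $\La$, put $H(f):=\log(Z^+_{\La,f}/Z^-_{\La,f})$. Then
\[
\partial H/\partial f_x=\av{\sigma_x}^+_{\La,f}-\av{\sigma_x}^-_{\La,f}\ge0.
\]
Pinning a set $A$ to plus rather than to minus increases $H$ by $4J(A,\La^c;f)$.

\step{1}{Aizenman--Wehr bound}
Let $u_r$ be the left hand side of \eqref{eq:decay1}. We claim that
\begin{equation}\label{eq:AW}
u_r\lesssim\eps^{-1}r^{-3/2}.
\end{equation}
Take $\La=\La_{r/2}$ and $U=\La_{r/4}$. The average $\zeta$ of $\eps\omega$ over $U$ is independent of the other components of the field, and has density at most $|U|^{1/2}/\eps$. As $\zeta$ ranges over $\R$, the function $H$ increases by $4J(U,\La^c;f)$, which is bounded by Proposition~\ref{prop:ann}. Hence $\bbE[\partial_\zeta H]\lesssim|U|^{1/2}/\eps$. On the other hand $\La\subset\La_r(x)$ for $x\in U$, so $\bbE[\partial_\zeta H]\ge|U|u_r$ by FKG. This proves \eqref{eq:AW}.

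\step{2}{Screening survives weak noise}
Let $\ell\le L$, $K\ge1$ and $t=K/V_\ell$. We claim that
\begin{equation}\label{eq:stab}
\bbE J_\ell(f\pm t\ind_W)\le J_\ell(t\ind_W)+C\big(K\eps^2\chi_\ell+|h|V_\ell\big).
\end{equation}
By symmetry it suffices to treat the plus sign. Let $m^{ss'}_x$ be the magnetization at $x$ with $\La_\ell$ pinned to $s$ and $\La_{4\ell}^c$ pinned to $s'$. Then
\[
4\,\partial_{f_x}J_\ell=\sum_{s,s'}ss'\,m_x^{ss'},\qquad 4\,\partial^2_{f_x}J_\ell=-\sum_{s,s'}ss'\,(m_x^{ss'})^2 .
\]
Each $x$ is at distance at least $\ell$ from one of the two pinned sets. Reversing that set changes $m_x$ by $O(\pi(\ell))$. Hence, in any field,
\[
|\partial_{f_x}J_\ell|\lesssim\pi(\ell),\qquad |\partial^2_{f_x}J_\ell|\lesssim\pi(\ell)\sum_{s,s'}|m_x^{ss'}|.
\]
The first bound accounts for the term $|h|V_\ell$, so we may take $h=0$.

Consider the field $\sqrt v\,\omega+t\ind_W$ with $v\le\eps^2$, and let $d_x$ be the distance from $x$ to the pinned sets. By FKG, $m_x^{ss'}$ lies between the two quantities $\av{\sigma_x}^\pm$ in the box $\La_{d_x-1}(x)$ with fields $\sqrt v\,\omega\pm t$. Their expectations are opposite. By DSS and GHS they are $O(\pi(d_x)+t\chi_\ell)=O(K\pi(d_x))$. By the Gaussian Poincar\'e inequality and Theorem~\ref{th:known}(a), their variances are $O(v\,d_x^3g(d_x)^2)=O(g(d_x))$. So $\bbE|m_x^{ss'}|\lesssim K\pi(d_x)$, and \eqref{eq:sums} gives
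\[
\Big|\frac{\mathrm d}{\mathrm dv}\bbE J_\ell\Big|=\frac12\Big|\sum_x\bbE\,\partial^2_{f_x}J_\ell\Big|\lesssim K\pi(\ell)V_\ell=K\chi_\ell .
\]
Integration over $v$ proves \eqref{eq:stab}.

\step{3}{From sites to blocks}
We show that, for $\ell=\lfloor\delta L\rfloor$ with a suitable constant $\delta>0$ and all small $\eps$,
\begin{equation}\label{eq:block}
j(n):=\bbE J(\La_\ell,\La_{n\ell}^c;f)\lesssim n^{-3/2}\qquad(n\ge2).
\end{equation}
By Proposition~\ref{prop:ann}, $j$ is bounded. Let $n\ge20$, $\La=\La_{n\ell}$, $A=\La_\ell$ and $A'=\La_{4\ell+1}$. Write $J_A(f):=J(A,\La^c;f)$, and likewise $J_{A'}(f)$.

By mixing, the conditional probability that $\sigma\equiv+$ on $A'$, given the spins on $\{|x|=9\ell\}$, varies by at most a constant factor. The same holds for $\sigma\equiv-$. Hence $J_{A'}(f)$ is at most a constant times the total variation distance between $\av{\cdot}^+_{\La,f}$ and $\av{\cdot}^-_{\La,f}$ on $\La_{9\ell}$. By Lemma~\ref{lem:blue}(i), this distance is at most $\P(\La_{9\ell}\dis\La^c)$. Covering $\La_{9\ell}$ by translates of $A$ and using Lemma~\ref{lem:blue}(ii), we find an absolute constant $C_0$ with
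\begin{equation}\label{eq:cover}
\bbE J_{A'}(f)\le C_0\,j(n-9).
\end{equation}

Put $f^\pm:=f\pm t\ind_W$, with $t=K/V_\ell$. By monotonicity of $H$,
\[
H(f;A\text{ pinned }+)\le H(f^+;A\text{ pinned }+)\le H(f^+)+4J_A(f^+),
\]
and there is a symmetric lower bound when $A$ is pinned to minus. With Lemma~\ref{lem:J}(iii) this gives
\begin{equation}\label{eq:absorb}
J_A(f)\le\tfrac14\big(H(f^+)-H(f^-)\big)+2\big(J_\ell(f^+)+J_\ell(f^-)\big)J_{A'}(f).
\end{equation}
Let $\zeta$ now be the average of $\eps\omega$ over $W$. Its standard deviation is of order $(\eps^2\chi_\ell)^{1/2}/V_\ell$. We use \eqref{eq:absorb} when $|\zeta|\le t$, and the bound $J_A\le J_{A'}$ otherwise. Since $J_{A'}(f)$ depends only on the field outside $A'$, it is independent of $\zeta$ and of $J_\ell(f^\pm)$. Therefore
\[
j(n)\le\tfrac14\,\bbE\big[H(f^+)-H(f^-);\,|\zeta|\le t\big]+\kappa\,\bbE J_{A'}(f),
\]
where $\kappa:=\bbP(|\zeta|>t)+2\bbE J_\ell(f^+)+2\bbE J_\ell(f^-)$.

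Choose first $K$ large, then $\delta$ small, then $\eps_0$ small. By Proposition~\ref{prop:screen}, \eqref{eq:stab} and \eqref{eq:reg}, we can arrange that $\kappa C_0\le\frac12$. From now on $K$ and $\delta$ are fixed, so that $\eps^2\chi_\ell\asymp1$.

The density of $\zeta$ is at least $cV_\ell$ on $[-2t,2t]$. On $\{|\zeta|\le t\}$, the difference $H(f^+)-H(f^-)$ is at most the integral of $\partial_\zeta H$ over this interval. So its contribution is at most
\[
CV_\ell^{-1}\,\bbE[\partial_\zeta H]\lesssim V_\ell^{-1}\ell^3\,u_{(n-3)\ell}\lesssim(\eps^2\chi_\ell)^{-1/2}n^{-3/2}\lesssim n^{-3/2},
\]
by \eqref{eq:AW}. Together with \eqref{eq:cover}, this gives $j(n)\le Cn^{-3/2}+\frac12j(n-9)$. Iteration yields \eqref{eq:block}.

\step{4}{Finite size criterion}
Let $R=n\ell$ and $\La=\La_{6R}$, and let $D$ be as in Lemma~\ref{lem:blue}(i). We claim that
\begin{equation}\label{eq:crit}
\bbE\,\P(\La_R\dis\La_{6R}^c)\longrightarrow0\quad\text{as }n\to\infty,\text{ uniformly in }\eps\text{ and }h.
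\end{equation}
Partition $\Z^3$ into cubes of side $\ell$, called \emph{blocks}. Let $\mathcal N$ be the number of blocks in $\La_{5R}$ that meet $D$. By \eqref{eq:block} and Lemma~\ref{lem:blue}(ii), its total expectation is $O(n^{3/2})$.

We explore $D$ as follows. Let $U_0$ be the union of the blocks disjoint from $\La_{4R}$. Given $U_k$, let $D_k$ consist of $\La^c$ and the sites joined to it by a blue path inside $U_k$. Let $Y_k$ be the set of blocks outside $U_k$ that contain a neighbor of $D_k$, and obtain $U_{k+1}$ by adding these blocks to $U_k$. Then $\sum_k|Y_k|\le6\mathcal N$. Let $T$ be the first $k$ for which a block of $Y_k$ meets $\La_{3R}$. If $D$ meets $\La_R$, then $T<\infty$.

Each block of $Y_k$ is adjacent to $U_0$ or to a block of $Y_i$ for some $i<k$. So, when $T<\infty$, a chain of at most $T+1$ adjacent blocks, each within distance $2\ell$ of $D$, leads from $U_0$ to $\La_{3R}$. By Lemma~\ref{lem:tort}, $T+1\ge n^{1+\alpha}$ with probability $1-o(1)$. By Markov's inequality, $\mathcal N\le n^{3/2+\alpha/4}$ with probability $1-o(1)$. If both bounds hold, $T<\infty$ and $n$ is large, then there is $k<T$ with
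\[
|Y_k|\le n^{1/2-\alpha/2}.
\]
Stop the exploration at the first such $k$, and condition on $\omega$ and on the exploration.

We have revealed that $(\sigma,\sigma')=(+,-)$ on $D_k$, some marks inside $D_k$, and that no edge from $D_k$ to $U_k\setminus D_k$ is blue. Put $\tau=(\sigma-\sigma')/2$. Such an edge, with endpoint $y\notin D_k$, contributes the weight
\[
e^{2\beta\tau_y}\big(1-(1-e^{-4\beta})\ind_{\{\tau_y=1\}}\big)=e^{-2\beta}+(1-e^{-2\beta})\ind_{\{\sigma_y=\sigma'_y\}} .
\]
Hence the conditional law outside $D_k$ is a mixture of laws of two independent Ising configurations on $\La\setminus D_k$. In each component some sites are pinned to a common value, and the two fields agree outside $Y_k$.

If $D$ meets $\La_R$, consider a blue path from $\La^c$ to $\La_R$ after its last visit to $D_k$. It shows that $Y_k\dis\La_R$ in $\La\setminus D_k$. By Lemma~\ref{lem:blue}(ii), Lemma~\ref{lem:J}(i) and Proposition~\ref{prop:ann}, this has conditional probability at most
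\[
4\,|Y_k|\,J(\ell,R)\lesssim n^{1/2-\alpha/2}\,n^{-1/2}=n^{-\alpha/2}.
\]
This proves \eqref{eq:crit}.

\step{5}{Conclusion}
Fix $n$ so that the quantity in \eqref{eq:crit} is below $\kappa_0$. Then $R\asymp L$. For $r\lesssim L$ and $|x|\lesssim L$, the theorem is just DSS.

Let $E_z:=\{\La_R(z)\dis\La_{6R}(z)^c\}$ for $z\in R\Z^3$. Given both copies outside $\La_{6R}(z)$, the probability of $E_z$ is largest for the boundary condition $(+,-)$. This largest value depends only on the disorder in $\La_{6R}(z)$. So the Peierls bound applies under the joint law of the disorder, the spins and the marks. A blue path therefore crosses $\La_r\setminus\La_{10R}$ with probability at most $Ce^{-cr/L}$.

In addition, given everything outside $\La_R(x)$, the site $x$ is joined to $\La_R(x)^c$ with probability $O(\pi(L))$, by Lemma~\ref{lem:blue}(i) and DSS. Hence $u_r=2\,\bbE\P(0\dis\La_r^c)\lesssim\pi(L)e^{-cr/L}$.

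For covariances, take two copies of the plus measure in a large box and use Lemma~\ref{lem:blue}(iii). We get a factor $\pi(L)$ at each of the two endpoints, and a crossing of $\La_{|x|/2}\setminus\La_{10R}$. This gives the bound $Cg(L)e^{-c|x|/L}$. By \eqref{eq:reg}, the two estimates imply \eqref{eq:decay1} and \eqref{eq:decay2}, with a smaller $c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:exp}]
Write $C_x:=\bbE\av{\sigma_0;\sigma_x}_{\eps,h}$.

\step{1}{Lower bound on correlations}
We claim that, for $\ell=\lfloor\delta L\rfloor$ with a small constant $\delta$,
\begin{equation}\label{eq:lower}
\sum_{x\in\La_{2\ell}}C_x\gtrsim\eps^{-2}.
\end{equation}
Let $U=\La_\ell$, $S=\sum_{x\in U}\sigma_x$ and $t=1/V_\ell$. For the free measure on $\La_{2\ell}$ in a field $f$, let $\Psi(f)$ be the logarithm of the partition function and $\mathcal V(f)$ the variance of $S$. By DSS, $\mathcal V(f)\lesssim V_\ell^2$. Put
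\[
\Phi(v):=\bbE\big[\Psi(\sqrt v\,\omega+t\ind_U)+\Psi(\sqrt v\,\omega-t\ind_U)-2\Psi(\sqrt v\,\omega)\big].
\]
By mixing, $\mathcal V(0)\gtrsim\mu(S^2)\gtrsim V_\ell^2$. Hence $\Phi(0)\ge2\log(1+\frac12t^2\mathcal V(0))\ge c$.

Denote the magnetizations in the three fields by $m^+_x$, $m^-_x$ and $m_x$. Then
\[
\Phi'(v)=-\frac12\sum_x\bbE\big[(m^+_x)^2+(m_x^-)^2-2m_x^2\big].
\]
By DSS, $|m_x^\pm-m_x|\lesssim t\chi_\ell=\pi(\ell)$. By symmetry and the Poincar\'e inequality, $\bbE m_x^2\lesssim g(\ell)$ for $v\le\eps^2$. So $|\Phi'|\lesssim\chi_\ell$, and $\Phi(\eps^2)\ge c/2$ if $\delta$ is small.

Since $\Phi(\eps^2)=\int_{-t}^t(t-|s|)\,\bbE\mathcal V(\eps\omega+s\ind_U)\,\mathrm ds$, there is $|s|\le t$ with $\bbE\mathcal V(\eps\omega+s\ind_U)\gtrsim V_\ell^2$. The Euclidean norm of $(s\ind_U-h)/\eps$ on $\La_{2\ell}$ is bounded. The Cameron--Martin formula and Cauchy--Schwarz then give
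\[
V_\ell^2\lesssim\big(\bbE[\mathcal V(\eps\omega+h)^2]\big)^{1/2}\lesssim V_\ell\,\big(\bbE\mathcal V(\eps\omega+h)\big)^{1/2}.
\]
By mixing, the variance of $S$ under $\av{\cdot}_{\eps,h}$ is at least $c\mathcal V(\eps\omega+h)$. Thus $|U|\sum_{x\in\La_{2\ell}}C_x\gtrsim V_\ell^2$, which is \eqref{eq:lower}.

\step{2}{Proof of \eqref{eq:exp1}}
By \eqref{eq:decay2} and \eqref{eq:reg}, $\sum_xC_x\lesssim\chi_L\asymp\eps^{-2}$ and $\sum_x|x|^2C_x\lesssim L^2\eps^{-2}$. With \eqref{eq:lower}, this gives $\chi\asymp\eps^{-2}$ and $\xi\lesssim L$. For small $\delta'$, the sites with $|x|\le\delta'L$ contribute at most $C\chi_{\delta'L}\le\chi/2$ to $\chi$. Hence $\xi\gtrsim L$.

The crossing estimate in Step~5 above bounds $\bbE\av{\sigma_0;\sigma_x}^+_{\La_r,f}$ by $Ce^{-c|x|/L}$, uniformly in $r\ge|x|$. By dominated convergence, $\bbE\av{\sigma_0}_{\eps,h}=\int_0^h\chi(\eps,h')\,\mathrm dh'\asymp h\eps^{-2}$.

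\step{3}{Proof of \eqref{eq:exp2}}
For $h=0$ the variable $m=\av{\sigma_0}_{\eps,0}$ is centered, and $\bbE[\omega_xm]=\eps C_x$. The inequalities of Bessel and Poincar\'e, with DSS, give
\[
\eps^2\sum_xC_x^2\le\bbE m^2\le\eps^2\sum_xG(0,x)\,C_x.
\]
The right hand side is $O(\eps^2L^3g(L)^2)=O(g(L))$. The left hand side is at least $c\eps^{-2}L^{-3}\asymp g(L)$, by \eqref{eq:lower} and Cauchy--Schwarz. Finally, Gaussian integration by parts and uniqueness of the Gibbs state yield
\[
\tfrac12\eps^2-F(\eps)=\frac12\int_0^{\eps^2}\bbE\big[\av{\sigma_0}_{\sqrt v,0}^2\big]\,\mathrm dv\asymp\eps^2g(L)\asymp L^{-3}.
\]
Here we used that $g(L(\sqrt v))$ increases with $v$, and that $L(\eps/2)\asymp L(\eps)$.
\end{proof}

\section{Proof of the annulus estimate}\label{sec:ann}

\begin{lemma}[Capacity inequality]\label{lem:cap}
Let $\Gamma$ be the covariance matrix of a finite ferromagnet in zero field, and let $\Sigma$ be a set of vertices that separates $a\notin\Sigma$ from $b\notin\Sigma$. Suppose that $\lambda>0$ and that the vector $\nu$ satisfies
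\[
\Gamma\nu\ge\lambda\Gamma(a,\cdot)+\lambda^{-1}\Gamma(b,\cdot)\quad\text{on }\Sigma.
\]
Then $2\Gamma(a,b)\le\nu\cdot\Gamma\nu$.
\end{lemma}

\begin{proof}
Let $k=\lambda\delta_a+\lambda^{-1}\delta_b$, $u=\Gamma(k-\nu)$ and $U=\{u>0\}$, so that $U\cap\Sigma=\emptyset$. Let $\Gamma_s$ be the covariance matrix when the couplings between $U$ and $U^c$ are multiplied by $s\in[0,1]$.

Fix $s$, and put $w=\Gamma_s^{-1}u$ and $X=w\cdot\sigma$. The derivative of $u\cdot\Gamma_s^{-1}u$ in the coupling of an edge $xy$ equals
\[
-\av{X^2;\sigma_x\sigma_y}=-2u_xu_y-\partial_t^2\av{\sigma_x;\sigma_y}_{tw}\big|_{t=0}.
\]
By DSS the covariance is maximal at $t=0$, so its second derivative is non-positive. Moreover $u_xu_y\le0$ on the edges between $U$ and $U^c$. Hence $u\cdot\Gamma_s^{-1}u$ increases with $s$. With $k'=k\ind_U$ we obtain
\[
(k-\nu)\cdot\Gamma(k-\nu)\ge u\cdot\Gamma_0^{-1}u\ge2u\cdot k'-k'\cdot\Gamma_0k'\ge2u\cdot k-\lambda^2-\lambda^{-2}.
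\]
The last step uses that no path inside $U$ joins $a$ to $b$. Expanding both sides gives $\nu\cdot\Gamma\nu\ge k\cdot\Gamma k-\lambda^2-\lambda^{-2}=2\Gamma(a,b)$.
\end{proof}

A \emph{network} is a finite graph obtained from a subgraph of $\Z^3$ by contracting some sets of vertices, with coupling $\beta$ on each edge and zero field. A set of sites is \emph{intact} if none of them is removed or contracted, and all edges between them are present. Suppose that $y,z$ lie in an intact set, at distance at least $d$ from its complement. Pinning the complement to plus and using Griffiths, DSS and Theorem~\ref{th:known}(b), we get
\begin{equation}\label{eq:upperG}
\av{\sigma_y\sigma_z}\le G(y,z)+Cg(d).
\end{equation}

\begin{lemma}\label{lem:block}
For every $c_1>0$ there are $c_2,C>0$ with the following property. Let $\La_{2\rho}$ be intact in a network, let $b$ be a vertex outside it, and put $u(y)=\av{\sigma_b\sigma_y}$ and $\Sigma=\{|y|=\rho\}$. Let $\Gamma$ be the covariance matrix after a box $\La_r$, with $r\le\rho/2$, is contracted to a vertex $a$. Suppose that
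\[
\Gamma(y,z)\ge c_1g(\rho)\quad\text{and}\quad\Gamma(a,y)\le c_2\pi(\rho)\qquad\text{for all }y,z\in\Sigma.
\]
Then $\Gamma(a,b)\le C\max_\Sigma u/\pi(\rho)$.
\end{lemma}

\begin{proof}
Let $\alpha=\max_\Sigma\Gamma(a,\cdot)$ and $\alpha'=\max_\Sigma\Gamma(b,\cdot)$, which we may assume positive. Let $\nu_0$ be the uniform probability on $\Sigma$. By \eqref{eq:upperG} and \eqref{eq:sums}, $\nu_0\cdot\Gamma\nu_0\lesssim g(\rho)$. Apply Lemma~\ref{lem:cap} with $\lambda=\sqrt{\alpha'/\alpha}$ and $\nu=2\sqrt{\alpha\alpha'}\,\nu_0/(c_1g(\rho))$. It gives
\[
\Gamma(a,b)\le C\alpha\alpha'/g(\rho).
\]
The covariance of $\sigma_b$ and $\sigma_y$ given $\sigma_a=+$ is $\Gamma(b,y)-\Gamma(a,b)\Gamma(a,y)$. By DSS and Griffiths it is at most $u(y)$. So $\alpha'\le\max_\Sigma u+\alpha\Gamma(a,b)$. If $Cc_2^2\le\frac12$, the last term can be absorbed, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ann}]
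\

\step{1}{Choice of a surface}
Let $m(y):=\mu(\sigma_y\,|\,\sigma\equiv+\text{ on }\La_r)$ and $\rho_k:=10^kr$, and let $y_k$ maximize $m$ on $\{|y|=\rho_k\}$. Put
\[
X_k:=\mu\big(\sigma_{y_k}\,\big|\,\text{spins outside }\La_{\rho_k/2}(y_k)\big)\big/\pi(\rho_k).
\]
By Theorem~\ref{th:known}(b), $|X_k|\le C$. For $j<k$, the Markov property and \eqref{eq:reg} give
\[
\mu(X_jX_k)=\frac{G(y_j,y_k)}{\pi(\rho_j)\pi(\rho_k)}\lesssim10^{-(k-j)/2}.
\]
The $X_k$ depend only on spins outside $\La_{4r}$. By Theorem~\ref{th:known}(c) and Bayes' formula, conditioning $\La_r$ to be plus changes the law of these spins by a bounded density. Hence
\[
\sum_{k\le n}\frac{m(y_k)}{\pi(\rho_k)}\lesssim\mu\Big(\Big|\sum_{k\le n}X_k\Big|\Big)\lesssim\sqrt n .
\]
Thus, for any $c_2>0$, there is $\rho$ with $10r\le\rho\le C(c_2)\,r$ such that $m\le\frac12c_2\pi(\rho)$ on $\Sigma=\{|y|=\rho\}$.

\step{2}{Thick annuli}
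Contract $\La_R^c$ to $b$ and $\La_r$ to $a$. By Griffiths, $\Gamma(y,z)\ge G(y,z)\ge c_1g(\rho)$ on $\Sigma$, with an absolute $c_1$. Take $c_2$ from Lemma~\ref{lem:block} and $\rho$ from Step~1. Pinning $a$ and $b$ to plus and using subadditivity in the field, we get on $\Sigma$
\[
\Gamma(a,y)\le m(y)+C\pi(R)\le c_2\pi(\rho),
\]
provided $R\ge M_0r$ for a large constant $M_0$. Also $u\lesssim\pi(R)$ on $\Sigma$. By Lemma~\ref{lem:block} and \eqref{eq:reg},
\begin{equation}\label{eq:thickann}
\tanh J(r,R)\lesssim\pi(R)/\pi(r)\lesssim(r/R)^{1/2}.
\end{equation}

\step{3}{Thin annuli}
It remains to bound $J(r,(1+\delta)r)$, and we may assume that $r$ is large. Fix $M$ with $\tanh J(s,Ms)\le\frac12$ for all $s$. Cover $\{|y|=(1+\delta/2)r\}$ by $N=N(\delta)$ boxes $\La_s(z)$ such that each $\La_{Ms+1}(z)$ lies in the annulus. Each has probability at least $\frac12$ not to be FK-connected to $\La_{Ms}(z)^c$. By FKG, $\tanh J=\phi(a\lr b)\le1-2^{-N}$.
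\end{proof}

\section{Proof of the screening estimate}\label{sec:screen}

We first show that critical FK clusters that cross an annulus have a large volume (Lemma~\ref{lem:thick}). This needs two local estimates.

\begin{lemma}[Continuity]\label{lem:holder}
Let $\delta\le\frac1{10}$ and $|y-x|\le\delta s$. In zero field, under any boundary condition outside $\La_s(x)$, we have $|\av{\sigma_x-\sigma_y}|\lesssim\sqrt\delta\,\pi(s)$.
\end{lemma}

\begin{proof}
Let $r=s/10$ and $e=ke_1$ with $k\le\delta s$. By monotonicity of $G$ along lines and \eqref{eq:sums},
\[
\sum_{w\in\La_{3r}}|G(0,w+e)-G(0,w)|\lesssim k\,r^2g(r)\lesssim\delta\chi_r .
\]
So for $w$ supported in $\La_r$, the variable $X=\sum_zw_z(\sigma_z-\sigma_{z+e})$ satisfies $\mu(X^2)\lesssim\delta\chi_r\|w\|_2^2$. By mixing, $\av X^2\lesssim\mu(X^2)$ under any boundary condition outside $\La_{3r}$. By duality,
\[
\sum_{z\in\La_r}\av{\sigma_z-\sigma_{z+e}}^2\lesssim\delta\chi_r .
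\]
Average this over a boundary condition drawn from $\mu$. For some $z\in\La_r$, the conditional expectation of $\sigma_z-\sigma_{z+e}$ then has second moment $O(\delta g(r))$. By translation invariance and Jensen's inequality, so does $\mu(\sigma_0-\sigma_e\,|\,\text{spins outside }\La_{4r})$. By mixing again, $|\av{\sigma_0-\sigma_e}|\lesssim\sqrt\delta\,\pi(r)$ under any boundary condition outside $\La_{5r}$. Three such steps along the axes lead from $x$ to $y$.
\end{proof}

\begin{lemma}[Connection implies volume]\label{lem:harnack}
Let $\La_\rho$ be intact in a network with free FK measure $\phi$. Let $b$ be a vertex outside $\La_\rho$, and let $N$ be the number of sites of $\La_\rho$ connected to $b$. For every $\delta\in(0,1)$,
\[
\phi(b\lr\La_{(1-\delta)\rho})\le C_\delta\,\phi\big[\min(N/V_\rho,1)\big].
\]
\end{lemma}

\begin{proof}
We may assume that $\rho$ is large. Put $u(y)=\phi(b\lr y)$.

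\step{1}{Boxes and points}
There is $M_1$ such that, whenever $\La_{M_1s}(x)\subset\La_\rho$,
\begin{equation}\label{eq:boxpoint}
\phi(b\lr\La_s(x))\lesssim\pi(s)^{-1}\max_{\La_{M_1s}(x)}u .
\end{equation}
To see this, we apply Lemma~\ref{lem:block}, centered at $x$, with $r=s$, surface radius $Ms$ and $M_1=M^2$, for a large constant $M$. Its second hypothesis holds because, by comparison of boundary conditions,
\[
\Gamma(a,y)\lesssim\pi(Ms)\,J(s,Ms/2)\lesssim M^{-1/2}\pi(Ms).
\]
For the first hypothesis, note that $\Gamma(y,z)$ is at least the correlation in the free box $\La_{M^2s}(x)$. Replace $\sigma_y$ and $\sigma_z$ by their conditional expectations given the spins outside boxes of radius $|y-z|/3$ around them. These are $O(\pi(|y-z|))$. By mixing, the free measure has density $1+O(M^{-1/2})$ with respect to $\mu$ on $\La_{2Ms}(x)$. So $\Gamma(y,z)\ge\frac12G(y,z)$ when $|y-z|\ge10$ and $M$ is large. For closer points, $\Gamma(y,z)\ge(\tanh\beta)^{30}$.

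\step{2}{Maximum and average}
Let $Q=\La_{(1-\delta/2)\rho}$, let $d(x)$ be the distance from $x$ to $Q^c$, and let $x\in Q$ maximize $d(x)^3u(x)$. We claim that
\begin{equation}\label{eq:supavg}
d(x)^3u(x)\lesssim\sum_{y\in Q}u(y).
\end{equation}
This is clear if $d(x)$ is bounded. Otherwise take $s=d(x)/(4M_1)$, and note that $u\le8u(x)$ on $\La_{d(x)/2}(x)$.

Let $|y-x|\le\delta's$. In $u(x)-u(y)=\av{\sigma_b(\sigma_x-\sigma_y)}$, replace $\sigma_x-\sigma_y$ by its conditional expectation given the spins outside $\La_s(x)$. If the cluster of $b$ avoids $\La_{s+1}(x)$, then reversing it shows that the contribution is zero. So Lemma~\ref{lem:holder} and \eqref{eq:boxpoint} give
\[
|u(x)-u(y)|\lesssim\sqrt{\delta'}\,\pi(s)\,\phi(b\lr\La_{s+1}(x))\lesssim\sqrt{\delta'}\,u(x).
\]
For a small constant $\delta'$ we get $u\ge u(x)/2$ on $\La_{\delta's}(x)$, and \eqref{eq:supavg} follows.

\step{3}{Second moment}
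Let $N'\le N$ be the number of sites of $Q$ connected to $b$. Cover $\La_{(1-\delta)\rho}$ by boxes of radius $\delta\rho/(4M_1)$. By \eqref{eq:boxpoint} and \eqref{eq:supavg},
\[
\phi(b\lr\La_{(1-\delta)\rho})\le C_\delta\,\phi[N']/V_\rho .
\]
By \eqref{eq:upperG}, $\phi(y\lr z)\le C_\delta G(y,z)$ on $Q$. Theorem~\ref{th:known}(d) then gives
\[
\phi[N'^2]\le C_\delta\sum_{y,z\in Q}(u(y)+u(z))\sqrt{G(y,z)}\le C_\delta V_\rho\,\phi[N'].
\]
We conclude using $\min(t,1)\ge t/\lambda-t^2/\lambda^2$, with $\lambda\ge1$ large.
\end{proof}

\begin{lemma}[Crossing clusters are thick]\label{lem:thick}
For every $\kappa>0$ there is $\theta>0$ such that the following holds for all large $r$ and every FK boundary condition on $\La_{5r}$. With probability at least $1-\kappa$, every cluster of the configuration in $\La_{5r}$ that joins $\La_r$ to $\{|x|=5r\}$ has at least $\theta V_r$ vertices.
\end{lemma}

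\begin{proof}
\

\step{1}{Regular boxes}
Consider the edges of an annulus of fixed aspect ratio, with any boundary condition. The number of their clusters that cross the annulus has a geometric tail. Indeed, explore these clusters one at a time. The remaining edges are always dominated by the measure with both boundaries wired together, under which a crossing has probability at most $1-c$ by Proposition~\ref{prop:ann}.

Let $n$ be large and $\rho=\lfloor r/n\rfloor$. For $z\in\rho\Z^3$ with $3r\le|z|\le4r$, put $B_z=\La_{4\rho}(z)$. Call $z$ \emph{regular} if the annulus between $\La_{3\rho}(z)$ and the boundary of $B_z$ has at most $k$ crossing clusters. Fix $k$ so that the Peierls bound applies. With probability $1-o(1)$ as $n\to\infty$, every cluster as in the statement meets $\La_\rho(z)$ for at least $cn$ regular points $z$.

A \emph{source} is a cluster of the configuration in $\La_{2r}$ that joins $\La_r$ to the boundary of $\La_{2r}$. For a suitable $k'$, there are at most $k'$ sources with probability at least $1-\kappa/2$. Number them in a fixed way, and fix one index. Split the points $z$ into a bounded number of classes with disjoint boxes $B_z$, and fix one class.

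\step{2}{Successes}
We build the cluster of the source in a canonical order. At each step, add the first unused open edge that touches the current set and is not inside a box. If it reaches a new vertex of a box $B_z$, add the whole cluster of that vertex within $B_z$. We call this a \emph{local cluster}.

For $0\le i\le k+1$, let $Q^i_z$ be the box centered at $z$ of radius $3\rho-i\rho/(k+1)$. Call $(z,i)$ a \emph{success} if $z$ is regular and the first local cluster that meets $Q_z^i$ also meets $Q^{i+1}_z$. If $z$ is regular and the cluster meets $\La_\rho(z)$, then $(z,i)$ is a success for some $i\le k$. Otherwise the first local clusters to meet $Q^0_z,\dots,Q^{k+1}_z$ would all be distinct, which contradicts regularity.

\step{3}{Each success has a price}
Fix $i$, and reveal all edges that are not inside one of the boxes $Q^i_z$. This determines the source and the regular points. Run the construction, revealing the edges of $Q_z^i$ when a local cluster first meets it. Call this a \emph{trial}. There is at most one trial per box. Let $Y_z=\min(N_z/V_\rho,1)$, where $N_z$ is the number of sites of this local cluster in $Q^i_z$.

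Suppose that $z$ is regular. Given all edges outside $Q_z^i$, the boundary condition on $Q^i_z$ is obtained from the one induced by the edges of $B_z$ alone by merging at most $k$ classes. So the two FK measures have a density ratio between $2^{-k}$ and $2^k$. The second one is the free measure on a network, in which the arriving local cluster is a single vertex $b$ and the interior of $Q_z^i$ is intact. By Lemma~\ref{lem:harnack},
\[
\P\big((z,i)\text{ is a success}\,\big|\,\text{past}\big)\le C_k\,\E[Y_z\,|\,\text{past}].
\]
Sum this over the trials that start while the total of the previous $Y_z$ is below $1$. The expected number of successes among them is at most $2C_k$. If the cluster of the source has fewer than $V_\rho$ vertices, then all trials are of this kind.

On the event of Step~1, a crossing cluster has at least $c_kn$ successes for some source, some class and some $i$. By Markov's inequality and a union bound, the probability that such a cluster has fewer than $V_\rho$ vertices is at most $C_kk'/n$. Take $n$ large, and note that $V_\rho\gtrsim n^{-3}V_r$.
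\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:screen}]
Let $\cG$ be the network obtained from $\Z^3$ by contracting $\La_\ell$ to $a$ and $\La^c_{4\ell}$ to $b$, and let $\phi$ be its FK measure. Put $t=K/V_\ell$. For a set of sites $B$, write $t(B):=t|B\cap W|$.

\step{1}{Reduction to a covariance}
Consider $\cG$ in the field $t\ind_W$. Given the spins on $W$, the variables $\sigma_a$ and $\sigma_b$ are independent. Their log-odds are bounded, by FKG and Proposition~\ref{prop:ann}. So the four values of $(\sigma_a,\sigma_b)$ have probabilities $p_{\pm\pm}\ge c$, and
\[
\av{\sigma_a;\sigma_b}_{t\ind_W}=4p_{+-}p_{-+}\big(e^{4J_\ell(t\ind_W)}-1\big)\gtrsim J_\ell(t\ind_W).
\]

\step{2}{Expansion over components}
In the zero-field high-temperature expansion of $\av{\sigma_a\sigma_b}$, let $w(A)$ be the total weight of the subgraphs in which the component of $a$ is $A$. Thus $b\in A$, and $\sum_Aw(A)=\av{\sigma_a\sigma_b}\le1$. Let $\cG\setminus A$ be the graph with the vertices of $A$ removed. Put
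\[
\mathcal R(A):=\frac{\av{e^{t\sum_{x\in W\setminus A}\sigma_x}}_{\cG\setminus A}}{\av{e^{t\sum_{x\in W}\sigma_x}}_{\cG}},
\]
with both averages at zero field. By Griffiths, $\mathcal R(A)\le1$.

By the switching lemma, $\av{\sigma_a;\sigma_b}_{t\ind_W}$ is the normalized weight of the pairs of currents, with sources $\{a,b\}$ and $\emptyset$, whose sum does not connect $a$ to the ghost. We keep only the constraint that the first current vanishes on the ghost edges at the vertices of $A$, the component of $a$ in its odd part. This gives
\begin{equation}\label{eq:covR}
\av{\sigma_a;\sigma_b}_{t\ind_W}\le\sum_Aw(A)\,\mathcal R(A).
\end{equation}

Adding independent Bernoulli$(\tanh\beta)$ edges to the high-temperature subgraph produces $\phi$ restricted to $\{a\lr b\}$; see \cite{GJ09,ADTW19}. Hence
\[
\phi(\,\cdot\,;a\lr b)=\sum_Aw(A)\,\P_A .
\]
Under $\P_A$ the edges of $A$ are open, the other edges touching $A$ are independent Bernoulli$(\tanh\beta)$, and the rest is an independent free FK configuration on $\cG\setminus A$. Let $\P_A^t$ be $\P_A$ tilted by $\prod_B\cosh t(B)$, the product being over the clusters $B$ of $\cG\setminus A$. This tilt amounts to adding ghost edges, so $\P_A^t$ dominates $\P_A$.

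Call $B$ \emph{attached} if an open edge joins it to $A$. The denominator of $\mathcal R(A)$ is the $\phi$-expectation of the product of $\cosh t(\cdot)$ over all clusters of $\cG$. Restrict this expectation to $\{a\lr b\}$. Use $\cosh x\ge e^x/2$ for the cluster of $a$, and $e^x/\cosh x=1+\tanh x$. We obtain
\begin{equation}\label{eq:key}
\sum_Aw(A)\,\mathcal R(A)\,\E_A^t[\Pi]\le2,\qquad \Pi:=e^{t(A)}\prod_{B\text{ attached}}\big(1+\tanh t(B)\big).
\end{equation}
It remains to show that $\E_A^t[\Pi]$ is large for most $A$.

\step{3}{Many small attached clusters}
Take $\theta$ from Lemma~\ref{lem:thick} with $\kappa=\kappa_0$. Let $M$ be a large constant, and let $s$ be the largest integer with $tV_{Ms}\le1$. Put $m=\lfloor\ell/(10s)\rfloor$. By \eqref{eq:reg}, $tV_s\ge c_M$ and $m\ge c_MK^{1/3}$ for large $K$, while $s\to\infty$ as $\ell\to\infty$.

Each $A$ crosses $W$. So we can fix a self-avoiding path $z_1,\dots,z_m$ in $s\Z^3$, depending only on $A$, such that $A$ meets each $\La_s(z_i)$ and $\La_{Ms}(z_i)\subset W$. Let $F_i$ be the increasing event that at least $\theta V_s$ sites of $\La_{5s}(z_i)$ are connected to $A$ within that box. If $F_i$ fails, then the conclusion of Lemma~\ref{lem:thick} fails in $\La_{5s}(z_i)$. By the Peierls bound under $\phi$,
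\[
\sum_Aw(A)\,\P_A\big(\text{fewer than }m/2\text{ of the }F_i\text{ occur}\big)\lesssim m^32^{-m}.
\]
Hence, apart from a family of $A$ of total weight $O(m^32^{-m})$,
\begin{equation}\label{eq:many}
\sum_i\P_A^t(F_i)\ge\sum_i\P_A(F_i)\ge m/4 .
\end{equation}

Let $F_i'$ be the event that a cluster of $\cG\setminus A$ joins $\La_{5s}(z_i)$ to $\La_{Ms}(z_i)^c$. Its $\P_A^t$-probability is at most that of a crossing in the full box $\La_{Ms}(z_i)$, with plus boundary condition and field $t$. Let $S$ be the total spin of this box. Relative to zero field, the Edwards--Sokal measure has density at most $e^{tS}$. By DSS and \eqref{eq:sums},
\[
\av{e^{2tS}}^+\le\exp\{CtV_{Ms}+Ct^2V_{Ms}^2\}\le C.
\]
Cauchy--Schwarz and Proposition~\ref{prop:ann} give $\P_A^t(F_i')\lesssim M^{-1/4}$. We fix $M$ so that this probability is at most $\frac18$.

Under \eqref{eq:many}, the expected number of indices for which $F_i\setminus F_i'$ occurs is at least $m/8$. A fixed fraction of these indices have disjoint boxes $\La_{Ms}(z_i)$. For each of them, the sites counted in $F_i$ lie in $A$ or in attached clusters contained in that box. Since $\prod_j(1+\tanh x_j)\ge1+\tanh\sum_jx_j$ for $x_j\ge0$, each contributes to $\Pi$ a separate factor of at least $1+\tanh(\theta tV_s)\ge1+c$. Therefore $\E_A^t[\Pi]\ge cm$.

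By Step~1, \eqref{eq:covR}, \eqref{eq:key} and $\mathcal R\le1$,
\[
\limsup_{\ell\to\infty}J_\ell(t\ind_W)\lesssim\limsup_{\ell\to\infty}\big(m^{-1}+m^32^{-m}\big)\lesssim K^{-1/3}.\qedhere
\]
\end{proof}

\appendix

\section{Tortuosity}

The following is a coarse-grained version of the argument of Aizenman and Burchard \cite{AB99}. We use the notation of Step~4 in the proof of Theorem~\ref{th:decay}.

\begin{lemma}\label{lem:tort}
There is $\alpha>0$ such that the following holds with probability $1-o(1)$ as $n\to\infty$, uniformly in $\ell$ and in the field. Every chain of adjacent blocks in $\La_{5R}$, each within distance $2\ell$ of $D$, whose ends are at least $R/2$ apart, has at least $n^{1+\alpha}$ blocks.
\end{lemma}

\begin{proof}
Join the centers of the blocks by a polygonal curve. Fix a large integer $b$, and let $m$ be maximal with $b^m\ell\le R/2$. A \emph{segment of level $j$} is a piece of the curve, stopped when it first reaches Euclidean distance $b^j\ell$ from its starting point. Start with the initial segment of level $m$. Cut each segment of level $j\ge1$ into consecutive segments of level $j-1$, its \emph{children}, and discard the remainder. There are at least $b$ children. Call the segment \emph{straight} if there are exactly $b$.

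Suppose that every segment of level $0$ has at least $m/2$ ancestors that are not straight. A uniformly random descent in the tree then reaches each of them with probability at most $(b(b+1))^{-m/2}$. So the curve has length at least $(b(b+1))^{m/2}\ell$. This exceeds $n^{1+\alpha}\ell$ for a suitable $\alpha>0$ and all large $n$. It remains to exclude a segment of level $0$ with at least $m/2$ straight ancestors.

In a straight segment of level $j$, the endpoints of the children lie on a polygon of length at most $(1+1/b)b^j\ell$ that joins the ends of the chord. Hence every point of the chord is within distance $O(w_j)$ of $D$, where $w_j:=b^{j-1/2}\ell$.

Specify the position $x$ of the segment of level $0$ up to distance $\ell$, in $O(n^3)$ ways. Specify the set of straight levels, in at most $2^m$ ways. For each such level, specify the ends of the chord up to distance $w_j$, in $O(b^3)$ ways. Fix $M$ with $4J(s,Ms)\le\frac12$ for all $s$.

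Along the chord of level $j$ we can then place $c\sqrt b$ separated boxes of radius $CMw_j$, at distance between $b^j\ell/8$ and $3b^j\ell$ from $x$, whose concentric boxes of radius $Cw_j$ meet $D$. For large $b$, boxes of different levels are separated too, and all lie in $\La_{6R}$. Each of these annuli is crossed by a blue path. By Lemma~\ref{lem:blue}(ii) and Lemma~\ref{lem:J}(i), this has probability at most $\frac12$ given the other annuli. The total probability is thus at most
\[
Cn^3\,2^m\big(Cb^3\,2^{-c\sqrt b}\big)^{m/2}.
\]
Since $n\le2b^{m+1}$, this tends to $0$ if $b$ is large enough.
\end{proof}

\begin{thebibliography}{ADTW19}

\bibitem[AB99]{AB99} M. Aizenman, A. Burchard, \emph{H\"older regularity and dimension bounds for random curves}, Duke Math. J. 99 (1999).

\bibitem[ADC21]{ADC21} M. Aizenman, H. Duminil-Copin, \emph{Marginal triviality of the scaling limits of critical 4D Ising and $\phi^4_4$ models}, Ann. of Math. 194 (2021).

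\bibitem[ADS15]{ADS15} M. Aizenman, H. Duminil-Copin, V. Sidoravicius, \emph{Random currents and continuity of Ising model's spontaneous magnetization}, Comm. Math. Phys. 334 (2015).

\bibitem[ADTW19]{ADTW19} M. Aizenman, H. Duminil-Copin, V. Tassion, S. Warzel, \emph{Emergent planarity in two-dimensional Ising models with finite-range interactions}, Invent. Math. 216 (2019).

\bibitem[AHP20]{AHP20} M. Aizenman, M. Harel, R. Peled, \emph{Exponential decay of correlations in the 2D random field Ising model}, J. Stat. Phys. 180 (2020).

\bibitem[AW90]{AW90} M. Aizenman, J. Wehr, \emph{Rounding effects of quenched randomness on first-order phase transitions}, Comm. Math. Phys. 130 (1990).

\bibitem[B57]{B57} G. Birkhoff, \emph{Extensions of Jentzsch's theorem}, Trans. Amer. Math. Soc. 85 (1957).

\bibitem[BS22]{BS22} A. Bowditch, R. Sun, \emph{The two-dimensional continuum random field Ising model}, Ann. Probab. 50 (2022).

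\bibitem[BK88]{BK88} J. Bricmont, A. Kupiainen, \emph{Phase transition in the 3d random field Ising model}, Comm. Math. Phys. 116 (1988).

\bibitem[CSZ17]{CSZ17} F. Caravenna, R. Sun, N. Zygouras, \emph{Polynomial chaos and scaling limits of disordered systems}, J. Eur. Math. Soc. 19 (2017).

\bibitem[CMR98]{CMR98} L. Chayes, J. Machta, O. Redner, \emph{Graphical representations for Ising systems in external fields}, J. Stat. Phys. 93 (1998).

\bibitem[DHX23]{DHX23} J. Ding, F. Huang, A. Xia, \emph{A phase transition and critical phenomenon for the two-dimensional random field Ising model}, arXiv:2310.12141.

\bibitem[DLX24]{DLX24} J. Ding, Y. Liu, A. Xia, \emph{Long range order for three-dimensional random field Ising model throughout the entire low temperature regime}, Invent. Math. 238 (2024).

\bibitem[DSS23]{DSS23} J. Ding, J. Song, R. Sun, \emph{A new correlation inequality for Ising models with external fields}, Probab. Theory Related Fields 186 (2023).

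\bibitem[DX21]{DX21} J. Ding, J. Xia, \emph{Exponential decay of correlations in the two-dimensional random field Ising model}, Invent. Math. 224 (2021).

\bibitem[FA79]{FA79} S. Fishman, A. Aharony, \emph{Random field effects in disordered anisotropic antiferromagnets}, J. Phys. C 12 (1979).

\bibitem[GJ09]{GJ09} G. Grimmett, S. Janson, \emph{Random even graphs}, Electron. J. Combin. 16 (2009).

\bibitem[GLZ26]{GLZ26} H. Guo, X. Li, Y. Zeng, \emph{Quasi-multiplicativity and scaling relations in three-dimensional critical percolation}, arXiv:2612.50439.

\bibitem[LMX26]{LMX26} X. Li, W. Mei, A. Xia, \emph{Scaling relations for the three-dimensional Ising model}, arXiv:2612.27027.

\bibitem[MMS77]{MMS77} A. Messager, S. Miracle-Sol\'e, \emph{Correlation functions and boundary conditions in the Ising ferromagnet}, J. Stat. Phys. 17 (1977).

\end{thebibliography}

\end{document}
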